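\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{tikz}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\N}{\mathcal{N}}

\title{Arctic curves for permutations without long increasing subsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The longest increasing subsequence of a uniform permutation of size $n$ has length about $2\sqrt n$. The exponential cost of forcing this length below $x\sqrt n$, with $x<2$, has been known since the 1990s. In this paper we find what the permutation looks like under this constraint. For every $x\in(0,2)$ its diagram converges to an explicit density on the square. The density vanishes in two corners, is constant in the other two, and is given in between by a solution of the complex Burgers equation. We obtain it by encoding the permutation as a family of non-intersecting paths and applying a difference operator. We then use a rigorous form of the tangent method to show that, with high probability, no point lies macroscopically beyond the arctic curve.
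\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Corteel, Keating and Nicoletti \cite{CKN} computed the arctic curve of bounded lecture hall tableaux. They wrote a tableau as a system of non-intersecting paths, or of dual paths, and moved one path. The resulting ratio of partition functions is a product, and its asymptotics give a family of lines whose envelope is the curve. In examples they found the same curve from a complex Burgers equation. Both arguments are heuristic in their paper. Here we answer a question about permutations in which dual paths and the Burgers equation also appear, and we use a rigorous variant of their first argument, the tangent method, to show that no point lies macroscopically beyond the arctic curve.

A uniform permutation of size $n$ has a longest increasing subsequence of length $(2+o(1))\sqrt n$ \cite{LS,VK}. Fix $x\in(0,2)$ and let $k=k(n)$ satisfy $k/\sqrt n\to x$. Our question is the following: \emph{what is the limit shape of a uniform permutation of size $n$ with no increasing subsequence longer than $k$?} These are the permutations that avoid the pattern $12\cdots(k+1)$.

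We realize the permutation by $n$ independent uniform points in $[0,1]^2$, conditioned to contain no increasing sequence of $k+1$ points, and we call this random set $\Pi_n$. The sorted coordinates are independent of the permutation $\pi$. So with high probability $\Pi_n$ is uniformly within $o(1)$ of the diagram $\{(i/n,\pi(i)/n)\}$. We write $L(s,t)$ and $L^*(s,t)$ for the lengths of the longest increasing sequences of $\Pi_n$ in $[0,s]\times[0,t]$ and in $[s,1]\times[t,1]$.

To state the answer, set
\begin{equation}\label{eq:p}
g=\frac1{x^2}+\frac14,\qquad b=\frac{4-x^2}{4+x^2},\qquad
z(w)=\frac{w(w-1)}{w-b},\qquad
p(w)=g\left(\frac{w^2-t}{z(w)}-s\,z(w)\right).
\end{equation}
For $(s,t)\in(0,1)^2$ and $u\in\R$ the equation $p(w)=u$ is a quartic. It has a root in $(-\infty,0)$ and a root in $(b,1)$. Let $w$ be one of the two remaining roots, with $\im w\ge0$, and let $\alpha(s,t,u)=\arg z(w)\in[0,\pi]$. Finally define $H=H(s,t)$ and $\beta=\beta(s,t)$ by
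\begin{equation}\label{eq:H}
H=\frac1\pi\int_{-\infty}^H\alpha(s,t,u)\,du,\qquad \beta=\alpha(s,t,H).
\end{equation}
We will see that $\alpha$ and $\beta$ do not depend on the choices made, and that they are continuous.

\begin{thm}\label{thm:main}
As $n\to\infty$, the uniform probability measure on $\Pi_n$ converges in probability to the measure with density
\begin{equation}\label{eq:rho}
\rho(s,t)=\left(\frac1x+\frac x4\right)^2\frac1\pi\left(\beta+\frac{\sin^2\beta}{\pi-\beta}\right),
\end{equation}
where $\sin^2\beta/(\pi-\beta)$ is $0$ for $\beta=\pi$. If $\beta(s,t)<\pi$, then $H$ is unique, and $L(s,t)/k\to H$ and $L^*(s,t)/k\to1-H$ in probability.
\end{thm}

There are three phases, drawn in Figure \ref{fig:phases}:
\begin{itemize}
\item Two \emph{empty} corners, where $\beta=0$ and $\rho=0$.
\item Two \emph{flat} corners, where $\beta=\pi$ and $\rho=(1/x+x/4)^2$.
\item A convex \emph{liquid} region, where $0<\beta<\pi$. An increasing sequence of length $k-o(k)$ passes through any given point of this region.
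\end{itemize}
Our second result says that the empty corners contain no points at all, and not only a vanishing proportion of them.

\begin{thm}\label{thm:arctic}
For every $z>0$ we have, in probability,
\begin{equation}\label{eq:h}
\min_{(s,t)\in\Pi_n}\left(sz+\frac tz\right)\longrightarrow h(z):=\frac{\bigl(z+1-\sqrt{(z+1)^2-4bz}\,\bigr)^2}{4z}.
\end{equation}
The envelope of the lines $sz+t/z=h(z)$ is the arctic curve
\begin{equation}\label{eq:curve}
S(w)=\frac{(b-w)^3}{(1-w)(w^2-2bw+b)},\qquad T(w)=\frac{(1-b)w^3}{w^2-2bw+b},\qquad 0\le w\le b.
\end{equation}
With probability tending to $1$, a given compact subset of the square lying strictly to the southwest of this curve contains no point of $\Pi_n$. By symmetry the same holds at the corner $(1,1)$.
\end{thm}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=5]
\draw (0,0) rectangle (1,1);
\foreach \a in {0,180}{
\begin{scope}[rotate around={\a:(0.5,0.5)}]
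\draw[red,very thick] plot[smooth] coordinates {(.25,0) (.1734,.0012) (.0993,.0118) (.0394,.0466) (.0191,.0787) (.0064,.1231) (.0009,.1804) (0,.25)};
\draw[blue,very thick] plot[smooth] coordinates {(0,.25) (.0022,.4111) (.0185,.5776) (.061,.7257) (.1338,.8403) (.232,.918) (.3449,.964) (.5702,.9969) (.75,1)};
\end{scope}}
\node at (.5,.5){liquid};
\node at (.09,.93){\small flat};
\node at (.91,.07){\small flat};
\node[left] at (0,.02){\small empty};
\node[right] at (1,.98){\small empty};
\end{tikzpicture}
\caption{The three phases for $x=2/\sqrt3$. The red curves are \eqref{eq:curve} and its half-turn.}
\label{fig:phases}
\end{figure}

The event on which we condition has probability $e^{-(c(x)+o(1))n}$. The constant $c(x)$ was found by Sepp\"al\"ainen \cite{Se} and by Deuschel and Zeitouni \cite{DZ}, using the work of Logan and Shepp \cite{LS}. Johansson \cite{Jo} studied the same regime through a unitary matrix model. These works control the Robinson--Schensted shape of the permutation, which does not determine where its points are. For fixed $k$, the diagram collapses onto the antidiagonal, and Hoffman, Rizzolo and Slivken \cite{HRS} found its fluctuations; see also \cite{BDFKM} for large deviations when $k=2$. Romik \cite{Ro} found the region filled by a permutation whose Robinson--Schensted shape is a square. The large deviation principle for permutons \cite{BDMW,BFW} does not answer our question, because the length of the longest increasing subsequence is not a continuous function of the permuton. In last passage percolation, Basu, Ganguly and Sly \cite{BGS} showed that geodesics delocalize under a lower tail conditioning. The closest explicit results that we know are for a lattice relative of our model, the five-vertex model, whose limit shapes de Gier, Kenyon and Watson \cite{dGKW} obtained from the Bethe ansatz. To our knowledge the limit of the conditioned permutation was not known for any $x\in(0,2)$.

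The tangent method is due to Colomo and Sportiello \cite{CS}, and Aggarwal \cite{A} made it rigorous for the ice model. The link between limit shapes and the Burgers equation goes back to Kenyon and Okounkov \cite{KO}. Encoding Robinson--Schensted shapes by paths is standard \cite{PS,OR}, and so is the use of difference operators to compute moments \cite{BC,BG}. The step particular to our problem is to cut the square in two and glue the paths of the two halves.

In Section \ref{combi} we define the paths and count them. In Section \ref{asym} we compute their limiting density. In Section \ref{burgers} we return to the permutation and prove Theorem \ref{thm:main}. In Section \ref{tangent} we prove Theorem \ref{thm:arctic} by the tangent method and give an example. Section \ref{conclu} lists some open questions.

\section{Combinatorics and counting}
\label{combi}

In this section $k\ge1$, $\theta>0$ and $(s,t)\in(0,1)^2$ are fixed. We use the standard properties of the Robinson--Schensted correspondence \cite[Chapter 7]{St}.

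\subsection{Configurations and tableaux}

A \emph{configuration} is a finite subset of the square. We give the configurations with $m$ points the \emph{weight} $\theta^{2m}$ times Lebesgue measure on unordered $m$-tuples. This is $e^{\theta^2}$ times the law of a Poisson process of intensity $\theta^2$. A configuration is \emph{admissible} if it has no increasing sequence of $k+1$ points. Let $Z_k$ be the total weight of the admissible configurations.

Cut the square along the vertical line at abscissa $s$. For $r\in[0,1]$ let $\lambda(r)$ be the Robinson--Schensted shape of the points in $[0,s]\times[0,r]$, and let $\mu(r)$ be that of the points in $[s,1]\times[r,1]$. The first row of a shape is the length of the longest increasing sequence. An increasing sequence crosses the cut at some height, so a configuration is admissible if and only if
\begin{equation}\label{eq:adm}
\lambda_1(r)+\mu_1(r)\le k\qquad\text{for all }r
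\end{equation}
other than the heights of its points.

\subsection{Paths and dual paths}

The rows of $\lambda(r)$ and the rows of $\mu(r)$ form two families of non-intersecting paths, and \eqref{eq:adm} couples them. As in \cite{CKN} we pass to the dual paths, which record the columns. The two families then merge into one. A \emph{signature} is a sequence of integers $\nu_1\ge\dots\ge\nu_k$.

\begin{dfn}
For an admissible configuration let $\nu(r)$ be the signature
\[
\nu(r)=(\mu'_1,\mu'_2,\dots,\mu'_{\mu_1},0,\dots,0,-\lambda'_{\lambda_1},\dots,-\lambda'_2,-\lambda'_1),
\]
where $\lambda=\lambda(r)$, $\mu=\mu(r)$ and primes denote conjugate partitions. The \emph{dual paths} are the $k$ non-intersecting paths $\ell_j(r)=\nu_j(r)+k-j$.
\end{dfn}

Write $\nu=\nu(t)$ and $\ell_j=\ell_j(t)$, and let $N(s,t)$ be the number of points in $[0,s]\times[0,t]$. Then
\begin{equation}\label{eq:read}
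N(s,t)=\sum_j\max(-\nu_j,0),\qquad L(s,t)=\#\{j:\nu_j<0\},\qquad L^*(s,t)=\#\{j:\nu_j>0\}.
\end{equation}

Let $dU$ be the Haar probability measure on the unitary group $U(k)$. Let $\xi_1,\dots,\xi_k$ be the eigenvalues of $U$, and put $\tau=\sum_i(\xi_i+\xi_i^{-1})$. The Schur functions $s_\nu=\det(\xi_i^{\ell_j})/\Delta$, where $\Delta=\prod_{i<j}(\xi_i-\xi_j)$, are orthonormal for $dU$. As in \cite{BK}, define coefficients $c_\nu(s,t)\ge0$ by
\[
F_{s,t}:=\exp\Bigl((1-s)\theta\sum_i\xi_i+t\theta\sum_i\xi_i^{-1}\Bigr)=\sum_\nu c_\nu(s,t)\,s_\nu .
\]

\begin{prop}\label{prop:count}
The weight of the admissible configurations with $\nu(t)=\nu$ is $c_\nu(s,t)\,c_\nu(t,s)$.
\end{prop}

\begin{proof}
Each time $r$ passes the height of a point, one entry of $\nu(r)$ decreases by $1$. The point lies to the right of the cut if this entry was positive, and to the left otherwise. So the path $\nu(\cdot)$ carries the same information as the heights and sides of the points together with the chains $\lambda(\cdot)$ and $\mu(\cdot)$. Every path of signatures with such steps occurs, provided that $\nu(0)\ge0$ and $\nu(1)\le0$.

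Fix such a path, with steps at $r_1<\dots<r_m$, and put $\lambda=\lambda(1)$ and $\mu=\mu(0)$, so that $m=|\lambda|+|\mu|$. Given the heights, the abscissas are independent and uniform. The points fall on the prescribed sides with probability $s^{|\lambda|}(1-s)^{|\mu|}$, and they then form two independent uniform permutations. The chain $\lambda(\cdot)$ encodes the insertion tableau of the left permutation. Hence it is produced by $f^\lambda$ of the $|\lambda|!$ permutations, where $f^\lambda$ counts standard tableaux. After a half-turn, which preserves shapes, the same holds on the right. The path therefore has weight
\[
\frac{((1-s)\theta)^{|\mu|}f^\mu}{|\mu|!}\cdot\theta^m\,dr_1\cdots dr_m\cdot\frac{(s\theta)^{|\lambda|}f^\lambda}{|\lambda|!}.
\]

By the Pieri rule, multiplying a Schur function by $\sum_i\xi_i^{\pm1}$ changes one entry of the signature by $\pm1$ in all possible ways. So the first factor is the coefficient of $s_{\nu(0)}$ in $\exp((1-s)\theta\sum\xi_i)$. Integrating over the steps below height $t$ multiplies this function by $\exp(t\theta\sum\xi_i^{-1})$, and we get $c_\nu(s,t)$. In the same way the last factor is the coefficient of $s_{\nu(1)}$ in $\exp(s\theta\sum\xi_i^{-1})$. The steps above height $t$, read downwards, multiply by $\exp((1-t)\theta\sum\xi_i)$, and we get $c_\nu(t,s)$.
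\end{proof}

Since $F_{s,t}\overline{F_{t,s}}=e^{\theta\tau}$, summing over $\nu$ gives the classical formula \cite{Ge,Ra}
\begin{equation}\label{eq:Z}
Z_k=\int e^{\theta\tau}\,dU .
\end{equation}

\subsection{Moving one variable}

For $q>0$ with $q\ne1$, set
\[
I(z)=\prod_{i=1}^k\frac{qz-\xi_i}{z-\xi_i},\qquad A_{s,t}(z)=(1-s)(q-1)z+\frac{t(q^{-1}-1)}z,
\]
\[
G_{s,t}=\frac1{q-1}\oint I(z)\,e^{\theta A_{s,t}(z)}\frac{dz}{2\pi iz}.
\]
The contour is the positively oriented boundary of the annulus $1/2<|z|<2$. The product $I$ records the effect of moving one variable, like the product that appears when one endpoint is moved in \cite{CKN}.

\begin{prop}\label{prop:move}
The integrals of $\sum_jq^{\ell_j}$ and of $(\sum_jq^{\ell_j})^2$ against the weight of the admissible configurations are
\[
\int G_{s,t}\,e^{\theta\tau}dU\qquad\text{and}\qquad\int G_{s,t}\,\overline{G_{t,s}}\,e^{\theta\tau}dU .
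\]
\end{prop}

\begin{proof}
Let $\mathcal D$ be the operator that multiplies by $\Delta$, sums over $j$ the results of replacing $\xi_j$ by $q\xi_j$, and divides by $\Delta$. Then $\mathcal Ds_\nu=(\sum_jq^{\ell_j})s_\nu$. On the other hand, the residue theorem gives
\[
\frac{\mathcal DF_{s,t}}{F_{s,t}}=\sum_je^{\theta A_{s,t}(\xi_j)}\prod_{i\ne j}\frac{q\xi_j-\xi_i}{\xi_j-\xi_i}=G_{s,t}.
\]
By Proposition \ref{prop:count} and orthonormality, the two quantities are $\int\mathcal DF_{s,t}\,\overline{F_{t,s}}\,dU$ and $\int\mathcal DF_{s,t}\,\overline{\mathcal DF_{t,s}}\,dU$.
\end{proof}

\section{Asymptotics of the paths}
\label{asym}

From now on $k/\sqrt n\to x$, and $g$ and $b$ are as in \eqref{eq:p}. Note that $g>1/2$, $0<b<1$ and $2g(1-b)=1$.

\subsection{The unitary model}

Let $\Prob_\theta$ be the probability measure $e^{\theta\tau}dU/Z_k$. The only asymptotic result that we quote is the following.

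\begin{thm}[\cite{GW,Jo,HP}]\label{thm:GW}
Suppose that $\theta/k\to g>1/2$. Under $\Prob_\theta$ the empirical measure of the eigenvalues converges in probability to the measure $\sigma$ with density
\[
\frac{2g}\pi\cos\frac\phi2\,\sqrt{\frac1{2g}-\sin^2\frac\phi2}
\]
on the arc of points $e^{i\phi}$, $|\phi|<\pi$, where $\sin^2(\phi/2)\le1/(2g)$. If $V(z)=\int\log|z-\xi|\,d\sigma(\xi)$, then $2V(e^{i\phi})+2g\cos\phi$ is constant on this arc.
\end{thm}

We have $\int\cos\phi\,d\sigma=1-1/(4g)$. For $z$ off the arc let
\[
w=w(z)=\tfrac12\Bigl(z+1+\sqrt{(z+1)^2-4bz}\Bigr),
\]
where the square root is analytic off the arc and asymptotic to $z$ at infinity. Then $z(w)=z$, $w(0)=0$ and $w(\infty)=\infty$. Moreover
\begin{equation}\label{eq:W}
W(z):=\int\frac{z\,d\sigma(\xi)}{z-\xi}=g\Bigl(\frac{w^2}z-z\Bigr)=\frac12\Bigl(\frac w{w-1}+\frac w{w-b}\Bigr).
\end{equation}
Indeed, the last two expressions are equal. They are bounded and analytic off the arc, they vanish at $z=0$, and their jump across the arc is $2\pi$ times the density of $\sigma$. In particular
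\begin{equation}\label{eq:pW}
p(w)=W+g(1-s)z-\frac{gt}z .
\end{equation}

We now tune $\theta$ to the number of points. The function $\theta\,\E_\theta\tau$ increases continuously from $0$ to $\infty$. Choose $\theta=\theta_n$ so that $\theta\tau_0=2n$, where $\tau_0=\E_\theta\tau$, and put
\[
Y=\mathbf 1_{\tau>0}\,(\tau/\tau_0)^{2n}e^{-\theta(\tau-\tau_0)}.
\]

\begin{lem}\label{lem:tune}
We have $\theta/k\to g$ and $0\le Y\le1$. There is $c>0$ such that, for large $n$, we have $\E_\theta Y\ge c$ and the admissible configurations with $n$ points have weight at least $cZ_k/\sqrt n$.
\end{lem}

\begin{proof}
If $\theta/k\to g'>1/2$, then $\theta\,\E_\theta\tau/(2k^2)\to g'-1/4$ by Theorem \ref{thm:GW}. Since $n/k^2\to g-1/4$, monotonicity gives $\theta_n/k\to g$, and $\tau_0$ is of order $k$. The bound $Y\le1$ follows from $\log y\le y-1$.

Under $\Prob_\theta$ the eigenvalues form a determinantal process. Its kernel is the orthogonal projection $P$ onto the polynomials in $\xi$ of degree less than $k$, for the weight $e^{\theta(\xi+1/\xi)}$. The variance of $\sum\xi_i$ is the squared Hilbert--Schmidt norm of $(1-P)\xi P$. This operator has rank one and norm at most $1$. Hence $\operatorname{Var}\tau\le4$, and $|\tau-\tau_0|\le4$ with probability at least $3/4$. On this event $\log Y\ge-Cn/\tau_0^2$, which is bounded below. So $\E_\theta Y$ is bounded away from $0$.

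By \eqref{eq:Z} and the symmetry $U\mapsto-U$, the admissible configurations with $n$ points have weight
\[
\frac{\theta^{2n}}{(2n)!}\int\tau^{2n}dU=2\,\frac{(2n)^{2n}e^{-2n}}{(2n)!}\,Z_k\,\E_\theta Y .
\]
Stirling's formula completes the proof.
\end{proof}

\subsection{The Laplace transform}

Let $m_n=\frac1k\sum_j\delta_{\ell_j/k}$, where the $\ell_j=\ell_j(t)$ come from $\Pi_n$.

\begin{prop}\label{prop:laplace}
For every real $\varepsilon\ne0$ we have, in probability,
\[
\int e^{\varepsilon u}dm_n(u)\longrightarrow\Lambda_{s,t}(\varepsilon):=\frac1\varepsilon\oint e^{\varepsilon p(w(z))}\frac{dz}{2\pi iz}.
\]
\end{prop}

\begin{proof}
Take $q=e^{\varepsilon/k}$ and $X=\frac1k\sum_jq^{\ell_j}$. Extracting the coefficient of $\theta^{2n}$ in Proposition \ref{prop:move} and in \eqref{eq:Z} gives
\[
\E X=\frac{\int\oint I(z)\,(\tau+A_{s,t}(z))^{2n}\frac{dz}{2\pi iz}\,dU}{k(q-1)\int\tau^{2n}dU}.
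\]
Both integrands are invariant under $(U,z)\mapsto(-U,-z)$, so we may restrict to $\tau>0$. Thus
\[
\E X=\frac1{k(q-1)\,\E_\theta Y}\ \E_\theta\oint I(z)\,\mathbf 1_{\tau>0}\Bigl(\frac{\tau+A_{s,t}(z)}{\tau_0}\Bigr)^{2n}e^{-\theta(\tau-\tau_0)}\frac{dz}{2\pi iz}.
\]
On the contour $I$ is bounded and $|A_{s,t}|\le C/k$. Using $\log y\le y-1$ again, we see that the integrand is bounded by a constant times $e^{C\theta/k}$. By Theorem \ref{thm:GW} we have, in $\Prob_\theta$-probability and uniformly on the contour,
\[
\frac\tau{\tau_0}\to1,\qquad I(z)\to e^{\varepsilon W(z)},\qquad\Bigl(1+\frac{A_{s,t}(z)}\tau\Bigr)^{2n}\to e^{\varepsilon g((1-s)z-t/z)}.
\]
By \eqref{eq:pW}, the integrand differs from $Ye^{\varepsilon p}$ by a bounded quantity that tends to $0$ in probability. Since $\E_\theta Y\ge c$ and $k(q-1)\to\varepsilon$, we get $\E X\to\Lambda_{s,t}(\varepsilon)$.

The same argument applies to $\E X^2$, with two contours and with $A_{s,t}(z)+\overline{A_{t,s}(z')}$ in place of $A_{s,t}(z)$. It gives $\E X^2\to\Lambda_{s,t}\overline{\Lambda_{t,s}}$. By Proposition \ref{prop:count}, the law of $\nu$ does not change when $s$ and $t$ are exchanged. So $\Lambda_{t,s}=\Lambda_{s,t}$ is real, and $\operatorname{Var}X\to0$.
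\end{proof}

Every subsequence has a further subsequence along which this convergence is almost sure for all rational $\varepsilon\ne0$. Hence $\Lambda_{s,t}$ is the Laplace transform of a probability measure $m$, and $m_n\to m$ in probability for the Wasserstein $1$-distance.

\subsection{The density of the paths}

We first locate the roots of $p(w)=u$. Since
\[
z(w)=w+b-1-\frac{b(1-b)}{w-b},
\]
the map $z$ preserves the upper half-plane, and $z'>0$ on $\R\setminus\{b\}$. The function $p$ has simple poles at $0,b,1,\infty$, and it behaves as follows between them:
\[
\begin{array}{c|cccc}
\text{interval}&(-\infty,0)&(0,b)&(b,1)&(1,\infty)\\\hline
\text{sign of }z&-&+&-&+\\
\text{limits of }p&-\infty,\ +\infty&-\infty,\ -\infty&+\infty,\ -\infty&+\infty,\ +\infty
\end{array}
\]
So for real $u$ there is an odd number of roots in each of $(-\infty,0)$ and $(b,1)$, and an even number in each of the other two intervals. After we remove one root from $(-\infty,0)$ and one from $(b,1)$, the two \emph{remaining roots} are either conjugate or in the same interval. This shows that $\alpha$ is well defined. It is continuous because $2\alpha+2\pi$ is the sum of $|\arg z|$ over the four roots. For $u$ negative enough, locally uniformly in $(s,t)$, the remaining roots lie in $(0,b)$ and $\alpha=0$.

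\begin{prop}\label{prop:density}
The measure $m$ has density $\alpha(s,t,u)/\pi$.
\end{prop}

\begin{proof}
Shrink the contour in Proposition \ref{prop:laplace} to a loop around the arc that leaves $z=0$ outside. The map $z\mapsto w(z)$ is injective and omits the values $b$ and $1$. So it sends the loop to a positively oriented curve that encloses $b$ and $1$ but not $0$. The moments of $m$ are $\frac1{j+1}\oint p^{j+1}\frac{d\log z}{2\pi i}$, so $m$ has compact support. For large $|u|$ its Stieltjes transform $C(u)=\int\frac{dm(v)}{u-v}$ satisfies
\[
C'(u)=\frac1{2\pi i}\oint\frac{d\log z}{p-u}=\frac d{du}\bigl(\log z(w_b)+\log z(w_1)\bigr).
\]
Here $w_b$ and $w_1$ are the roots of $p(w)=u$ close to $b$ and $1$. The points $b$ and $1$ themselves do not contribute, because $p$ has poles there.

When $\im u>0$ no root is real. Letting $u\to i\infty$, we see that exactly two roots lie in the lower half-plane, namely $w_b$ and $w_1$, and that $z(w_b)\sim-u/(gs)$ and $z(w_1)\sim g(1-t)/u$. Since $C(\infty)=0$, analytic continuation gives
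\[
\im C(u)=\pi+\arg z(w_b)+\arg z(w_1)\qquad(\im u>0),
\]
where the sum is over the two lower roots and the arguments lie in $(-\pi,0)$. In particular $\im C$ is bounded, so $m$ has a density.

Now let $u$ tend to a real value that is not critical for $p$. One of the lower roots tends to a root in $(b,1)$ at which $p'<0$, and contributes $-\pi$. The other tends to one of the remaining roots, and contributes $-\alpha$. So $\im C\to-\alpha$, and Stieltjes inversion gives the result.
\end{proof}

\section{The Burgers equation and the limit shape}
\label{burgers}

\subsection{Two primitives}

By \eqref{eq:p} we have $\partial_sp=-gz$ and $\partial_tp=-g/z$. So at a non-real root of $p(w)=u$, the function $z$ of $(s,t,u)$ solves
\[
\partial_sz=gz\,\partial_uz,\qquad\partial_tz=\frac gz\,\partial_uz .
\]
The first equation is the complex Burgers equation, up to scaling. We use these equations in integrated form, which remains valid across the phase boundaries. Let $w$ be a remaining root with $\im w\ge0$, and set
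\[
M(s,t,u)=\frac1\pi\im\int_{b/2}^w(u-p)\,d\log z,\qquad K(s,t,u)=\frac1\pi\im\int_{b/2}^w(u-p)\,dz,
\]
where the paths of integration run in the upper half-plane.

\begin{lem}\label{lem:MK}
The functions $M$ and $K$ are well defined and $C^1$ on $(0,1)^2\times\R$. With $z=z(w)$ we have
\[
\partial_uM=\frac\alpha\pi,\quad\partial_sM=\frac g\pi\im z,\quad\partial_tM=-\frac g\pi\im\frac1z,\quad\partial_uK=\frac1\pi\im z,\quad\partial_tK=\frac{g\alpha}\pi .
\]
Moreover $M=K=0$ if $w\in(0,b)$, $M=u$ if $w\in(-\infty,0)\cup(b,1)$, and $M=1$ if $w\in(1,\infty)$.
\end{lem}

\begin{proof}
Both forms are real on the real axis. So the imaginary part of each integral is constant as $w$ runs over one of the four intervals, and $M$ and $K$ do not depend on the choice of $w$. The roots vary continuously and avoid the poles, so $M$ and $K$ are continuous.

Where the roots are simple, the integrands vanish at $w$. We may then differentiate with $w$ held fixed, which gives the stated formulas and a similar one for $\partial_sK$. All these expressions extend continuously to $(0,1)^2\times\R$. Solving $p(w)=u$ for any one of $s,t,u$ gives a nonconstant rational function of $w$, which has finitely many critical values. So each coordinate line has only finitely many points where a root is multiple, and the formulas hold everywhere.

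By \eqref{eq:W} and \eqref{eq:pW}, the form $p\,d\log z$ has residues $0,0,1$ at $w=0,b,1$. Hence $(u-p)\,d\log z$ has residues $u,-u,u-1$ there. Passing above these poles gives the values of $M$.
\end{proof}

In particular $M(s,t,\cdot)$ is the distribution function of $m$, and \eqref{eq:H} reads $M(s,t,H)=H$. The function $M-u$ is nonincreasing in $u$, nonnegative at $0$ and nonpositive at $1$. So the solutions $H$ form either a single point or an interval on which $\alpha=\pi$. It follows that $\beta$ is well defined and continuous, and that $H$ is unique when $\beta<\pi$.

\subsection{The three phases}

\begin{prop}\label{prop:phases}
Let $(s,t)\in(0,1)^2$.
\begin{enumerate}
\item We have $\beta=0$ if and only if $p(w)\ge0$ for some $w\in(0,b)$ or $p(w)\le1$ for some $w>1$.
\item We have $\beta=\pi$ if and only if $p'(w)\le0$ for some $w<0$ or $p'(w)\ge0$ for some $w\in(b,1)$.
\end{enumerate}
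The region where $0<\beta<\pi$ is convex.
\end{prop}

\begin{proof}
Suppose that $\beta=0$. At $u=H$ the remaining roots lie in $(0,b)$ or in $(1,\infty)$, and then $H=M$ equals $0$ or $1$ respectively. Conversely, if $p\ge0$ somewhere on $(0,b)$, then $p=0$ has a root there. So $M(s,t,0)=0$ and $\beta=\alpha(s,t,0)=0$. The interval $(1,\infty)$ is treated in the same way.

By Lemma \ref{lem:MK}, every $u$ with $\alpha=\pi$ solves \eqref{eq:H}. So $\beta=\pi$ if and only if some equation $p(w)=u$ has three roots, counted with multiplicity, in $(-\infty,0)$ or in $(b,1)$. This happens exactly when $p'$ vanishes on one of these intervals.

For fixed $w$, both $p(w)$ and $p'(w)$ are affine in $(s,t)$. So the liquid region is an intersection of half-planes.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $Q$ be the quantile function of $m$. Since $m_n\to m$ for the Wasserstein distance, the nondecreasing function $y\mapsto\nu_{k+1-\lceil ky\rceil}/k$ converges to $Q(y)-y$ in $L^1(0,1)$, in probability. If $\beta<\pi$, then $Q(y)-y$ is negative for $y<H$ and positive for $y>H$. By \eqref{eq:read} this proves the statements about $L$ and $L^*$.

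For every $(s,t)$, formula \eqref{eq:read} also gives
\begin{equation}\label{eq:N}
\frac{N(s,t)}{k^2}\longrightarrow\N(s,t):=\int_0^H(y-Q(y))\,dy=\max_{v\in\R}\Bigl(\int_{-\infty}^vM(s,t,u)\,du-\frac{v^2}2\Bigr).
\end{equation}
For the last equality, note that the function of $v$ is concave and that its maximizers are the solutions $H$. At such a point $\int_{-\infty}^HM\,du=\int_0^H(H-Q(y))\,dy$.

It remains to differentiate $\N$ twice. By Lemma \ref{lem:MK} we have $\partial_sM=g\,\partial_uK$, so the derivative in $s$ of the function being maximized is $gK(s,t,v)$. This takes a single value on the set of maximizers, because $\im z=0$ where $\alpha=\pi$. The maximizers lie in $[0,1]$, so $\N$ is differentiable in $s$, with continuous derivative
\[
J(s,t):=\partial_s\N=gK(s,t,H).
\]
We claim that for each $s$, and for all $t$ with at most two exceptions,
\begin{equation}\label{eq:J}
\partial_tJ=\frac{g^2}\pi\Bigl(\beta+\frac{\sin^2\beta}{\pi-\beta}\Bigr).
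\end{equation}

If $\beta<\pi$, the implicit function theorem applied to $M(s,t,H)=H$ gives $\partial_tH=-g\im(1/z)/(\pi-\beta)$. Hence
\[
\partial_tJ=g\,\partial_tK+g\,\partial_uK\,\partial_tH=\frac{g^2}\pi\Bigl(\beta-\frac{\im z\,\im(1/z)}{\pi-\beta}\Bigr).
\]
This is \eqref{eq:J}, since $\arg z=\beta$.

Next suppose that $p'$ takes both signs on $(-\infty,0)$ or on $(b,1)$. Then for some $u$ the equation $p(w)=u$ has three simple roots in that interval, and they persist for nearby $t$. So we can take $H=u$ for all these $t$. We get $\partial_tJ=g\,\partial_tK=g^2$, which is \eqref{eq:J} with $\beta=\pi$.

By Proposition \ref{prop:phases}, the only case left is that $p'$ vanishes on one of these two intervals without changing sign. Since $\partial_tp'=gz'/z^2>0$, this happens for at most one $t$ per interval. The claim follows.

The function $J$ is continuous, and the right side of \eqref{eq:J} is bounded and continuous. So we can integrate in $t$ and then in $s$. Since $k^2/n\to x^2$ and $gx=1/x+x/4$, the proportion of points of $\Pi_n$ in any closed rectangle inside the open square tends in probability to the integral of $\rho$ over that rectangle. No mass escapes to the boundary, because each coordinate of the points is asymptotically uniform. This completes the proof. \qed

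\section{Tangent method}
\label{tangent}

Theorem \ref{thm:main} still allows $o(n)$ points in an empty corner. To exclude them we look at the outermost path of the configuration. This is the set $\Gamma$ of its \emph{minimal} points, those with no other point to their southwest. It is a decreasing sequence. We will compare the weight of a single path with the ratio $Z_k/Z_{k-1}$, and find that $\Gamma$ must touch every tangent line of the curve \eqref{eq:curve}.

For a nonempty configuration and $z>0$, let $\varphi(z)$ be the minimum of $sz+t/z$ over its points. It depends only on $\Gamma$. We keep the value $\theta=\theta_n$ from Lemma \ref{lem:tune}.

\subsection{A single path}

For $\eta>0$ and an integer $R\ge1$, put
\[
\Sigma=2\sinh(\eta/2)\sum_{|i|\le R}\varphi(e^{-i\eta})+2e^{-(R+1/2)\eta}.
\]

\begin{lem}\label{lem:single}
The nonempty decreasing sequences with $\Sigma\le y$ have weight at most $(1+\theta^2)^{2R+1}e^{\theta y}$.
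\end{lem}

\begin{proof}
For any $z>0$, the decreasing sequences in a rectangle of width $a$ and height $a'$ have weight
\[
\sum_{j\ge0}\frac{(\theta^2aa')^j}{j!^2}\le e^{\theta(az+a'/z)}.
\]
For $|i|\le R$ let $(s_i,t_i)$ be the point that attains $\varphi(e^{-i\eta})$. As $i$ increases, these points move weakly to the right and down. Add the corners $(s_{-R-1},t_{-R-1})=(0,1)$ and $(s_{R+1},t_{R+1})=(1,0)$. All other points of the sequence lie in the rectangles spanned by consecutive points of this list.

Use $z_i=e^{-(i+1/2)\eta}$ in the rectangle between the points $i$ and $i+1$. Summation by parts gives
\[
\sum_{i=-R-1}^R\Bigl(z_i(s_{i+1}-s_i)+\frac{t_i-t_{i+1}}{z_i}\Bigr)=\Sigma .
\]
So once the points $(s_i,t_i)$ are chosen, the others have weight at most $e^{\theta y}$. Each $(s_i,t_i)$ either repeats the previous point or is a new point of weight at most $\theta^2$.
\end{proof}

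\subsection{Adding a path}

The formula for $h$ in \eqref{eq:h} shows that $h(1/z)=h(z)$. It also shows that $h(z(w))=w^2/z(w)$ for $w\in(0,b)$, and $z$ maps this interval bijectively onto $(0,\infty)$. In particular $h(z)\le\min(z,1/z)$. Let
\[
\mathcal A=\int_0^\infty h(z)\frac{dz}z .
\]

\begin{lem}\label{lem:ratio}
We have $Z_k/Z_{k-1}\ge e^{\theta\mathcal A-o(k)}$.
\end{lem}

\begin{proof}
By \eqref{eq:Z} and the Weyl integration formula,
\[
\frac{Z_k}{Z_{k-1}}=\frac1k\,\E\int_{-\pi}^\pi e^{2\theta\cos\phi}\prod_{i=1}^{k-1}|e^{i\phi}-\xi_i|^2\,\frac{d\phi}{2\pi},
\]
where the expectation is for the unitary model of size $k-1$. Since $\sigma$ has a bounded density, we may replace $d\phi$ by $d\sigma$ at the cost of a constant factor, and $V$ is continuous. Jensen's inequality and Theorem \ref{thm:GW} then give
\[
\log\frac{Z_k}{Z_{k-1}}\ge k\int\bigl(2V(e^{i\phi})+2g\cos\phi\bigr)\,d\sigma-o(k)=k\,(2V(1)+2g)-o(k).
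\]
For $0<z<1$, formula \eqref{eq:W} reads $gh(z)=gz+W(z)=gz+zV'(z)$. As $V(0)=0$, we get
\[
g\mathcal A=2\int_0^1\bigl(g+V'(z)\bigr)\,dz=2g+2V(1).
\]
The lemma follows because $\theta/k\to g$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:arctic}}

\emph{The envelope.} For $w\in(0,b)$ and $z=z(w)$ we have $p(w)=g(h(z)-sz-t/z)$. So the envelope of the lines is given by $p(w)=p'(w)=0$. These two equations are
\begin{equation}\label{eq:env}
sz^2+t=w^2,\qquad sz^2-t=\frac{w^2(w^2-2w+b)}{w^2-2bw+b},
\end{equation}
and their solution is $(S(w),T(w))$. Both coordinates are positive. They are less than $b^2$ by the first equation, because $w<b$ and $z>w/b$.

At $(s,t)=(S(w),T(w))$ the function $p$ has a double zero in $(0,b)$. It can have no other zero there, so $p\le0$ on $(0,b)$. Thus the curve lies on or above all the lines. The region strictly to its southwest is the union of the open half-planes $sz+t/z<h(z)$, intersected with the square.

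\emph{Upper bound.} Take $s=S(w)+\delta$ and $t=T(w)+\delta$ with $\delta>0$ small. Now $p<0$ on $(0,b)$. So at $u=0$, either $\alpha>0$ or the remaining roots lie in $(1,\infty)$. In both cases $M(s,t,0)>0$, and \eqref{eq:N} gives $\N(s,t)>0$. With probability tending to $1$ there is then a point of $\Pi_n$ to the southwest of $(s,t)$. As $\delta$ is arbitrary, we have for every $z>0$ that
\begin{equation}\label{eq:upper}
\varphi(z)\le h(z)+o(1)\qquad\text{in probability}.
\end{equation}

\emph{Lower bound.} Removing $\Gamma$ from an admissible configuration leaves no increasing sequence of $k$ points. So the admissible configurations with $\Sigma\le y$ have weight at most $Z_{k-1}$ times the bound in Lemma \ref{lem:single}. By Lemmas \ref{lem:tune} and \ref{lem:ratio}, for fixed $\eta$, $R$ and $\delta>0$, the configuration $\Pi_n$ satisfies
\begin{equation}\label{eq:lower}
\Prob(\Sigma\le\mathcal A-\delta)\le C\sqrt n\,(1+\theta^2)^{2R+1}e^{\theta(\mathcal A-\delta)}\,\frac{Z_{k-1}}{Z_k}\longrightarrow0 .
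\end{equation}

Fix $z_0>0$ and $\varepsilon>0$. There is $\eta_0>0$, depending only on $z_0$, $\varepsilon$ and $x$, such that $\varphi(z_0)\le h(z_0)-\varepsilon$ implies $\varphi(z)\le h(z)-\varepsilon/2$ whenever $|\log(z/z_0)|\le\eta_0$. Choose $\eta$ small and then $R$ large. If $\varphi$ is replaced by $h$, then $\Sigma$ becomes a Riemann sum for $\mathcal A$ plus a small term, and we can make it less than $\mathcal A+\varepsilon\eta_0/8$. On the event $\varphi(z_0)\le h(z_0)-\varepsilon$, the terms with $e^{-i\eta}$ near $z_0$ lower this sum by at least $\varepsilon\eta_0/2$. We apply \eqref{eq:upper} to the finitely many other terms. So on this event $\Sigma\le\mathcal A-\varepsilon\eta_0/4$, except with probability $o(1)$. By \eqref{eq:lower} the event has probability tending to $0$. This proves \eqref{eq:h}.

Finally, a compact set strictly to the southwest of the curve is covered by finitely many half-planes $sz+t/z<h(z)-\varepsilon$. With probability tending to $1$, none of them contains a point of $\Pi_n$. \qed

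\subsection{Examples}

The arctic curve meets the sides of the square at $(b^2,0)$ and $(0,b^2)$. By Proposition \ref{prop:phases}, the boundaries of the flat corners lie on the envelope of a second family of lines, those with $p'(w)=0$. These lines are given by the second equation in \eqref{eq:env}. With $D=w^2-2bw+b$, their envelope is
\[
s=\frac{(w-b)^3(w^3-3bw^2+3bw-b^2)}{D^3},\qquad
t=\frac{(1-b)w^3\bigl((1+b)w^3-6bw^2+3b(1+b)w-2b^2\bigr)}{D^3},
\]
for $w\in(-\infty,0)\cup(b,1)$.

At the center of the square $H=1/2$ by symmetry. The relevant root is $w=b+i\sqrt{b(1-b)}$, and $\cos\beta=2b-1$. So $\rho(1/2,1/2)$ tends to $1$ as $x\to2$, and it is asymptotic to $\sqrt2/(\pi x)$ as $x\to0$.

For $x=2/\sqrt3$ we have $g=1$ and $b=1/2$. The arctic curve joins $(1/4,0)$ to $(0,1/4)$. The density is $4/3$ in the flat corners and $2/3+8/(3\pi^2)$ at the center. This is the case shown in Figure \ref{fig:phases}.

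\section{Conclusion, open problems and future work}
\label{conclu}

We have found the limit shape and the arctic curve of a uniform permutation with no increasing subsequence longer than $x\sqrt n$, for every $x\in(0,2)$. Several questions remain.

We did not determine the limit of $L(s,t)/k$ inside the flat corners. There a positive proportion of the $\nu_j$ are $o(k)$, and the weak limit of the paths does not give their signs. We expect the points in these corners to look locally like a Poisson process.

Our results are laws of large numbers. The dual paths are non-intersecting, so Proposition \ref{prop:count} should also give access to fluctuations. We expect the Airy process along the curve \eqref{eq:curve}.

Finally, one can condition on the whole Robinson--Schensted shape and not only on its first row. The two halves of the square then interact through all the rows, and the gluing of Section \ref{combi} no longer applies. It would be interesting to find the limit shape in that setting.

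\begin{thebibliography}{99}

\bibitem{A}
A.~Aggarwal, Arctic boundaries of the ice model on three-bundle domains, {\em Invent. Math.} 220 (2020).

\bibitem{BGS}
R.~Basu, S.~Ganguly and A.~Sly, Delocalization of polymers in lower tail large deviation, {\em Comm. Math. Phys.} 370 (2019).

\bibitem{BDMW}
J.~Borga, S.~Das, S.~Mukherjee and P.~Winkler, Large deviation principle for random permutations, arXiv:2206.04660.

\bibitem{BFW}
J.~Borga, V.~F\'eray and P.~Winkler, Permutons, arXiv:2611.12104.

\bibitem{BC}
A.~Borodin and I.~Corwin, Macdonald processes, {\em Probab. Theory Related Fields} 158 (2014).

\bibitem{BK}
A.~Borodin and J.~Kuan, Asymptotics of Plancherel measures for the infinite-dimensional unitary group, {\em Adv. Math.} 219 (2008).

\bibitem{BDFKM}
T.~Budzinski, V.~Dubach, V.~F\'eray, M.~S.~Kammoun and M.~Ma\"ida, Large deviation principles for pattern-avoiding permutations, and limit shapes for constrained Mallows permutations, arXiv:2604.23751.

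\bibitem{BG}
A.~Bufetov and V.~Gorin, Representations of classical Lie groups and quantized free convolution, {\em Geom. Funct. Anal.} 25 (2015).

\bibitem{CS}
F.~Colomo and A.~Sportiello, Arctic curves of the six-vertex model on generic domains: the tangent method, {\em J. Stat. Phys.} 164 (2016).

\bibitem{CKN}
S.~Corteel, D.~Keating and M.~Nicoletti, Arctic curves phenomena for bounded lecture hall tableaux, arXiv:1905.02881.

\bibitem{dGKW}
J.~de Gier, R.~Kenyon and S.~S.~Watson, Limit shapes for the asymmetric five vertex model, {\em Comm. Math. Phys.} 385 (2021).

\bibitem{DZ}
J.-D.~Deuschel and O.~Zeitouni, On increasing subsequences of i.i.d.\ samples, {\em Combin. Probab. Comput.} 8 (1999).

\bibitem{Ge}
I.~M.~Gessel, Symmetric functions and P-recursiveness, {\em J. Combin. Theory Ser. A} 53 (1990).

\bibitem{GW}
D.~J.~Gross and E.~Witten, Possible third-order phase transition in the large-$N$ lattice gauge theory, {\em Phys. Rev. D} 21 (1980).

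\bibitem{HP}
F.~Hiai and D.~Petz, A large deviation theorem for the empirical eigenvalue distribution of random unitary matrices, {\em Ann. Inst. H. Poincar\'e Probab. Statist.} 36 (2000).

\bibitem{HRS}
C.~Hoffman, D.~Rizzolo and E.~Slivken, Scaling limits of permutations avoiding long decreasing sequences, preprint (2019).

\bibitem{Jo}
K.~Johansson, The longest increasing subsequence in a random permutation and a unitary random matrix model, {\em Math. Res. Lett.} 5 (1998).

\bibitem{KO}
R.~Kenyon and A.~Okounkov, Limit shapes and the complex Burgers equation, {\em Acta Math.} 199 (2007).

\bibitem{LS}
B.~F.~Logan and L.~A.~Shepp, A variational problem for random Young tableaux, {\em Adv. Math.} 26 (1977).

\bibitem{OR}
A.~Okounkov and N.~Reshetikhin, Correlation function of Schur process with application to local geometry of a random 3-dimensional Young diagram, {\em J. Amer. Math. Soc.} 16 (2003).

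\bibitem{PS}
M.~Pr\"ahofer and H.~Spohn, Scale invariance of the PNG droplet and the Airy process, {\em J. Stat. Phys.} 108 (2002).

\bibitem{Ra}
E.~M.~Rains, Increasing subsequences and the classical groups, {\em Electron. J. Combin.} 5 (1998).

\bibitem{Ro}
D.~Romik, Permutations with short monotone subsequences, {\em Adv. in Appl. Math.} 37 (2006).

\bibitem{Se}
T.~Sepp\"al\"ainen, Large deviations for increasing sequences on the plane, {\em Probab. Theory Related Fields} 112 (1998).

\bibitem{St}
R.~P.~Stanley, {\em Enumerative Combinatorics, Volume 2}, Cambridge University Press, 1999.

\bibitem{VK}
A.~M.~Vershik and S.~V.~Kerov, Asymptotics of the Plancherel measure of the symmetric group and the limiting form of Young tableaux, {\em Soviet Math. Dokl.} 18 (1977).

\end{thebibliography}
\end{document}
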